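# Propagation of chaos for kinetic particles with integrable forces, and the three-dimensional Vlasov–Poisson equation as a vanishing-noise limit of point charges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ second-order particles with a mean-field force, independent initial data, and velocity noise with diffusion coefficient $\sigma$. We prove propagation of chaos in total variation, without cutoff, for repulsive forces that are merely locally integrable. The result holds as long as the limit solution is regular. It covers the whole Riesz range $0\le s<d-1$, where the known range was $s<d/2$. The estimate is explicit in $\sigma$. For the exact Coulomb force in three dimensions it yields the Vlasov–Poisson equation on every finite time interval whenever $N^{-2/3}\ll\sigma_N\ll1$. Newtonian attraction is also covered, with a softening length that may be stretched-exponentially small.

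## 1. Introduction

### 1.1 The problem

Consider $N\ge2$ particles $Z_i=(X_i,V_i)\in\mathbb R^d\times\mathbb R^d$ solving

$$
\mathrm dX_i=V_i\,\mathrm dt,\qquad 
\mathrm dV_i=\frac1N\sum_{j\ne i}K(X_i-X_j)\,\mathrm dt-\gamma V_i\,\mathrm dt+\sqrt{2\sigma}\,\mathrm dB_i. \tag{1}
$$

The initial states are independent with density $f_0$. The $B_i$ are independent Brownian motions, independent of the initial states. Let $F_{N,k}(t)$ be the law of $(Z_1,\dots,Z_k)$ at time $t$. Propagation of chaos means that $F_{N,k}(t)\to f_t^{\otimes k}$, where $f$ solves

$$
\mathcal R_{K,\gamma,\sigma}[f]:=\partial_tf+v\cdot\nabla_xf+(K*\rho)\cdot\nabla_vf-\operatorname{div}_v(\gamma vf+\sigma\nabla_vf)=0,\qquad \rho=\int f\,\mathrm dv. \tag{2}
$$

The main examples are the Riesz forces $K(x)=\pm x/|x|^{s+2}$, which are locally integrable exactly when $s<d-1$. For the Coulomb exponent $s=d-2$, equation (2) is the Vlasov–Poisson–Fokker–Planck (VPFP) equation if $\sigma>0$, and the Vlasov–Poisson equation if $\gamma=\sigma=0$.

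### 1.2 Known results

**General forces without cutoff.** Hauray and Jabin [14] treated forces less singular than $|x|^{-1}$, and Jabin and Wang [16] treated bounded forces. Bresch, Duerinckx and Jabin [3] reached $K\in L^2_{\rm loc}$. Duerinckx and Jabin [7] derived the two-dimensional Vlasov–Poisson equation. For monokinetic data, see Duerinckx and Serfaty [25, Appendix].

**Fixed noise and repulsive forces.** Bresch, Jabin and Soler [4] derived two-dimensional VPFP for short times. Feng and Wang [9] treated $0<s<d/2$, hence three-dimensional VPFP, for short times.

The best results are those of Jiang and Wu, also for $0<s<d/2$. In the three-dimensional Coulomb case they obtain two total variation bounds:

- $C^kN^{-b}$, for any $b<1/3$, on a short time interval [18];
- $C_T^kN^{-e^{-c_TT}/q}$, for $q>3$, on any interval $[0,T]$ [19].

For $d/2\le s<d-1$, the available results need short times and specially correlated initial data [4, 18].

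**Vanishing noise.** Nam and Nguyen [23] derived the Vlasov equation, without a rate, for odd forces with $|K|\le C|x|^{-s-1}$ and $s<(d-1)/2$. They take $\sigma_N=N^{-\theta}$ with $1/2<\theta<1$. This just misses the three-dimensional Coulomb force. They state that case, and quantitative estimates, as open problems.

**Cutoff forces.** The three-dimensional results that allow Newtonian attraction cut the force off at a distance which is a negative power of $N$; see [5, 6, 8, 15, 21]. The smallest such distance we know is $N^{-5/12+\eta}$, due to Feistl-Held and Pickl [8] for the system without noise.

### 1.3 Results

Write $z=(x,v)$, and let $\|\cdot\|_1$ denote the $L^1$ or total variation norm.

**Theorem 1 (Vlasov–Poisson from point charges).** *Let $d=3$ and $K(x)=x/|x|^3$. Let $f_0\in C_c^\infty(\mathbb R^6)$ be a probability density, and let $f$ be the global solution of the Vlasov–Poisson equation with this datum. For every $T$ there is $C=C(f_0,T)$ such that, for all $1\le k\le N$, $\sigma\in(0,1]$ and $\gamma\in[0,1]$,*

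$$
\sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le Ck\Big(\frac{N^{-1/3}}{\sqrt\sigma}+\sigma+\gamma\Big).
$$

In particular, chaos propagates for $\gamma=0$ and $\sigma_N=N^{-\theta}$ with $0<\theta<2/3$. The noise amplitude $\sqrt{\sigma_N}$ only has to be large compared with the interparticle distance $N^{-1/3}$.

To state the general results, let

$$
[h]=\inf\{\|h_1\|_1+\|h_2\|_\infty:\ h=h_1+h_2\}
$$

be the norm of $L^1+L^\infty$ on $\mathbb R^d$, and set

$$
\omega_N(K)=\inf_{K=K_1+K_2}\Big([K_1]+N^{-1/2}\big[|K_2|^2\big]^{1/2}\Big).
$$

Then $\omega_N(K)\to0$ for every $K\in L^1+L^\infty$. Indeed, $K\mathbf 1_{|K|>\lambda}\to0$ in $L^1$ as $\lambda\to\infty$, and the remainder is bounded by $\lambda$.

If $|K(x)|\le A(1+|x|^{-s-1})$ with $0\le s<d-1$, splitting at $|x|=N^{-1/d}$ gives

$$
\omega_N(K)\le C_{A,d,s}\begin{cases}N^{-1/2},& s+1<d/2,\\ N^{-1/2}\sqrt{\log N},& s+1=d/2,\\ N^{-(d-1-s)/d},& s+1>d/2.\end{cases} \tag{3}
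$$

For $M\ge1$, call a family of probability densities $f\in C([0,T];L^1(\mathbb R^{2d}))$ **$M$-regular** if, with $w_t(x)=\int|\nabla_vf_t|\,\mathrm dv$,

$$
\|f_0\|_\infty,\quad \int\big(|v|^2+\log(1+|x|)\big)f_t,\quad \|\rho_t\|_\infty,\quad \|w_t\|_1,\quad \|w_t\|_\infty\ \le M\qquad(t\le T).
$$

Call it **regular** if this holds for some $M$. For smooth, rapidly decaying data, regular solutions exist locally in time for every $K\in L^1+L^\infty$, and globally for three-dimensional VPFP (Section 5).

For $d\ge2$, call $K$ **repulsive** if it is locally Lipschitz on $\mathbb R^d\setminus\{0\}$ and $K=-\nabla W+K_0$, where:

- $K_0$ is bounded;
- $W\in W^{1,1}(\mathbb R^d)\cap C^1(\mathbb R^d\setminus\{0\})$ is even and nonnegative;
- $W(x)\to+\infty$ as $x\to0$.

Every force $x/|x|^{s+2}$ with $0\le s<d-1$ is repulsive: take for $W$ its potential multiplied by a radial cutoff.

**Theorem 2 (repulsive forces, no cutoff).** *Let $K$ be repulsive, and fix $\sigma>0$ and $\gamma\ge0$. Let $f$ be a regular solution of (2) on $[0,T]$. Then (1) has a unique global strong solution, and for $1\le k\le N$,*

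$$
\sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le Ck\,\omega_N(K),
$$

*with $C$ independent of $N$ and $k$.*

This settles the remaining range $d/2\le s<d-1$, which contains the Coulomb force in every dimension $d\ge4$. For three-dimensional VPFP it gives $C_T\,kN^{-1/3}$. Unlike in [19], the exponent does not deteriorate with $T$, and the dependence on $k$ is linear.

For the last result, fix an even probability density $\chi\in C_c^\infty(\mathbb R^d)$ and put $\chi_\varepsilon=\varepsilon^{-d}\chi(\cdot/\varepsilon)$.

**Theorem 3 (arbitrary sign).** *Let $0<\varepsilon\le1$. The constants below are independent of $N$, $k$ and $\varepsilon$.*

*(a) Let $K\in L^1+L^\infty$ be arbitrary. Fix $\sigma>0$ and $\gamma\ge0$, and let $f$ be a regular solution of (2) on $[0,T]$. The particles with force $K*\chi_\varepsilon$ satisfy*

$$
\sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le Ck\Big(\omega_N(K)+\omega_N(K)^2\log\frac2\varepsilon+r(\varepsilon)\Big),
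$$

*where $r(\varepsilon)$ is independent of $N$ and tends to $0$ with $\varepsilon$.*

*(b) Let $d=3$ and $f_0\in C_c^\infty$, and let the particles interact through $-x/(|x|^2+\varepsilon^2)^{3/2}$. Put $\delta=N^{-1/3}\sigma^{-1/2}$. Fix $\sigma>0$ and $\gamma\ge0$, and let $f$ solve the gravitational VPFP equation. Then for every $T$,*

$$
\sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le Ck\Big(\delta+\delta^2\log\frac2\varepsilon+\varepsilon\Big).
$$

*If instead $f$ solves the gravitational Vlasov–Poisson equation, the same bound holds with $\sigma+\gamma$ added in the parentheses, uniformly for $\sigma\in(0,1]$ and $\gamma\in[0,1]$.*

Thus gravitational VPFP is obtained for any softening $\varepsilon_N\to0$ with $\log(1/\varepsilon_N)=o(N^{2/3})$.

We do not treat the deterministic system $\sigma=0$, and we do not remove the softening completely for attractive forces.

### 1.4 Method

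The starting point is an idea of Blaustein [1, Lemma 3.1], introduced for a singular limit of a FitzHugh–Nagumo model. To compare two Fokker–Planck equations in $L^1$, he splits the difference of their drifts into two parts. One is measured in $L^2$ and absorbed by the diffusion. The other is measured in $L^1$, at the cost of one derivative of a solution.

We apply this splitting on the $N$-particle phase space. We compare the full law with $f\otimes P$, where $P$ is the law of the system from which particle 1 has been deleted. There are two errors.

1. The force of particle 1 on the others is split as above. Its $L^2$ part is small because of the factor $1/N$. Its $L^1$ part costs a velocity derivative of $P$, which entropy dissipation controls.
2. The force of the others on particle 1 differs from $K*\rho$. By exchangeability, this error is bounded linearly by the distance being estimated.

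Under $f\otimes P$, particle 1 is independent of the others and has a bounded spatial density. Every singular term is therefore integrated against a bounded function. The result is a single Grönwall inequality, with no hierarchy.

Several ingredients have precedents. Deleting a particle is the cavity method of statistical physics; see also the partial Girsanov transforms of [17]. Fisher information was used for singular mean-field limits in [10], and bounded solutions of the backward equation in [3]. The weight $w$ appears in the weak–strong $L^1$ stability estimate of [20].

## 2. The main estimate

All three theorems follow from one estimate for smooth forces. It allows $f$ to be an approximate solution. We write $C_b^\infty$ for the smooth functions that are bounded together with all their derivatives.

**Theorem 4.** *Let $K\in C_b^\infty(\mathbb R^d;\mathbb R^d)$ with $[K]\le M$, and let $0\le\gamma\le M$ and $0<\sigma\le M$. Let $f$ be $M$-regular, and suppose that $R=\mathcal R_{K,\gamma,\sigma}[f]$ belongs to $L^1((0,T)\times\mathbb R^{2d})$. Put*

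$$
\delta=\omega_N(K)/\sqrt\sigma,\qquad \ell=\log(2+\|K\|_\infty).
$$

*Then there is $C=C(d,T,M)$ such that, for $1\le k\le N$,*

$$
\sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le Ck\big(\delta+\delta^2\ell+\|R\|_{L^1_{t,z}}\big). \tag{4}
$$

*The term $\delta^2\ell$ can be omitted if*

$$
K=-\nabla W+K_0,\qquad W\in C_b^\infty\text{ even and nonnegative},\qquad \|W\|_1,\ \|K_0\|_\infty\le M. \tag{5}
$$

We use three elementary facts. First, for $g\ge0$,

$$
\sup_y\int|h(\pm(x-y))|\,g(x)\,\mathrm dx\le[h]\max(\|g\|_1,\|g\|_\infty). \tag{6}
$$

Second, $[h]$ is monotone in $|h|$. The inequality $2|h|\le\lambda+|h|^2/\lambda$ therefore gives $[h]\le[|h|^2]^{1/2}$, and so

$$
[K]\le\sqrt N\,\omega_N(K). \tag{7}
$$

Third, Young's inequality and $|h*\chi_\varepsilon|^2\le|h|^2*\chi_\varepsilon$ give

$$
[K*\chi_\varepsilon]\le[K],\qquad \omega_N(K*\chi_\varepsilon)\le\omega_N(K). \tag{8}
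$$

## 3. Proof of Theorem 4

In this section $C$ depends only on $d,T,M$. Write $Z=(z_1,\dots,z_N)$, $V=(v_1,\dots,v_N)$ and $F=F_{N,N}$. The generator of (1) is

$$
\mathcal L=\sum_{i=1}^N\Big(v_i\cdot\nabla_{x_i}+\Big(\frac1N\sum_{j\ne i}K(x_i-x_j)-\gamma v_i\Big)\cdot\nabla_{v_i}+\sigma\Delta_{v_i}\Big).
$$

### 3.1 A stability lemma

The following is a sharpened form of [1, Lemma 3.1]. There the $L^1$ error appears under a square root, which would prevent Grönwall's lemma from closing. Here it appears linearly, and the quadratic error is evaluated on the comparison density.

**Lemma 5.** *Let $(G_t)$ be a weakly continuous family of probability densities with $G_0=F_0$. Suppose that, in the sense of distributions,*

$$
\partial_tG=\mathcal L^*G+S+\operatorname{div}_V(bG).
$$

*Then*

$$
\|F_t-G_t\|_1\le\int_0^t\|S_\tau\|_1\,\mathrm d\tau+2\Big(\frac1\sigma\int_0^t\!\!\int|b|^2G\Big)^{1/2}.
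$$

*Proof.* Write the right side as $\alpha+2\beta$. The left side is at most $2$, so we may assume $\alpha\le2$ and $\beta\le1$.

Fix $\varphi\in C_c^\infty$ with $|\varphi|\le1$. Let $\Phi_\tau(Z)$ be the expectation of $\varphi$ at time $t$ for the solution of (1) started from $Z$ at time $\tau$. The noise is additive and the drift has bounded derivatives of all positive orders. Hence $\Phi$ is $C^1$ in time and smooth in $Z$, with bounded $Z$-derivatives. It satisfies

$$
|\Phi|\le1,\qquad(\partial_\tau+\mathcal L)\Phi=0,\qquad(\partial_\tau+\mathcal L)\Phi^2=2\sigma|\nabla_V\Phi|^2.
$$

Both $\Phi$ and $\Phi^2$ are admissible test functions. To see this, multiply them by a cutoff $\zeta(Z/m)$. The drift grows at most linearly, so $\mathcal L(\zeta(\cdot/m))$ is uniformly bounded and tends to $0$ pointwise. The cutoff errors then vanish by dominated convergence.

Put $y^2=\sigma\int_0^t\int|\nabla_V\Phi|^2G$, which is finite. Testing with $\Phi^2$ gives

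$$
2y^2=\int\varphi^2G_t-\int\Phi_0^2G_0-\int_0^t\!\!\int\big(\Phi^2S-2\Phi\,\nabla_V\Phi\cdot b\,G\big)\le1+\alpha+2\beta y.
$$

Thus $y^2\le1+\alpha+\beta^2\le4$. Since $\int\Phi_0G_0=\int\varphi F_t$, testing with $\Phi$ gives

$$
\int\varphi\,(G_t-F_t)=\int_0^t\!\!\int\big(\Phi S-\nabla_V\Phi\cdot b\,G\big)\le\alpha+\beta y\le\alpha+2\beta.
$$

Take the supremum over $\varphi$. ∎

### 3.2 The comparison density

Let $P_t(z_2,\dots,z_N)$ be the law of system (1) with particle 1 deleted. We keep the factor $1/N$ in the force, and $P_0=f_0^{\otimes(N-1)}$. Both $F_t$ and $P_t$ are symmetric densities. Define

$$
G_t(Z)=f_t(z_1)P_t(z_2,\dots,z_N),\qquad u(t)=\|F_t-G_t\|_1.
$$

Let $P^{(k-1)}$ be the marginal of $P$ in $z_2,\dots,z_k$. Taking marginals of $F-G$ in $z_1,\dots,z_k$ and in $z_2,\dots,z_k$ gives

$$
\|F_{N,k}-f\otimes P^{(k-1)}\|_1\le u,\qquad\|F_{N,k-1}-P^{(k-1)}\|_1\le u.
$$

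Hence $\|F_{N,k}-f\otimes F_{N,k-1}\|_1\le2u$. It follows that

$$
\|F_{N,k}-f^{\otimes k}\|_1\le2ku,\qquad\|P^{(1)}-f\|_1\le2u. \tag{9}
$$

It therefore suffices to bound $u$. Set

$$
E=K*\rho,\qquad E^N(x)=\frac1N\sum_{j\ge2}K(x-x_j).
$$

The equations for $f$ and $P$ and the product rule give

$$
\partial_tG-\mathcal L^*G=R(z_1)P+(E^N-E)(x_1)\cdot\nabla_vf(z_1)\,P+\frac1N\sum_{j\ge2}\operatorname{div}_{v_j}\big(K(x_j-x_1)G\big). \tag{10}
$$

The next two subsections provide the estimates for the last two terms.

### 3.3 A law of large numbers

We fix a time and omit it from the notation. Write $\|h\|_w=\int|h(x)|w(x)\,\mathrm dx$.

**Lemma 6.** $\ \mathbb E_P\|E^N-E\|_w\le C\big(u+\omega_N(K)\big).$

*Proof.* For $z'=(x',v')$ put $\phi_x(z')=K(x-x')-E(x)$. Then $\int\phi_xf=0$ for each $x$. The field $E$ is an average of translates of $K$. So (6) gives $\|E\|_w\le M[K]$ and

$$
\int|\phi_x(z')|\,w(x)\,\mathrm dx\le a:=2M[K]\qquad\text{for every }z'. \tag{11}
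$$

Define

$$
Y(x)=\frac1N\sum_{j\ge1}\phi_x(z_j),\qquad Y'(x)=\frac1N\sum_{j\ge2}\phi_x(z_j).
$$

We have $E^N-E=Y'-E/N$, $\|Y-Y'\|_w\le a/N$ and $\|Y\|_w\le a$. Therefore

$$
\mathbb E_P\|E^N-E\|_w\le\mathbb E_G\|Y\|_w+\frac{2a}N\le\mathbb E_F\|Y\|_w+au+\frac{2a}N. \tag{12}
$$

For $\eta>0$ let $\psi(y)=y/\max(|y|,\eta)$. This map is bounded by $1$ and is $\eta^{-1}$-Lipschitz. Also $|y|\le\eta+y\cdot\psi(y)$. Since $F$ and $Y$ are symmetric in the particles,

$$
\begin{aligned}
\mathbb E_F\|Y\|_w&\le M\eta+\mathbb E_F\int\phi_x(z_1)\cdot\psi(Y(x))\,w(x)\,\mathrm dx\\
&\le M\eta+au+\int\mathbb E_G\big[\phi_x(z_1)\cdot\psi(Y(x))\big]\,w(x)\,\mathrm dx.
\end{aligned} \tag{13}
$$

In the second line we used (11) to replace $F$ by $G$.

Under $G$, the variable $\phi_x(z_1)$ is centered and independent of $Y'(x)$. We may therefore subtract $\psi(Y'(x))$ from $\psi(Y(x))$ inside the expectation. Since $Y-Y'=\phi_x(z_1)/N$, this gives

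$$
\mathbb E_G\big[\phi_x(z_1)\cdot\psi(Y(x))\big]\le\int\min\Big(2|\phi_x|,\frac{|\phi_x|^2}{N\eta}\Big)f.
$$

Let $K=K_1+K_2$, and let $\phi_x=\phi_{x,1}+\phi_{x,2}$ be the corresponding decomposition into centered functions. Since $|\phi_x|\le2\max(|\phi_{x,1}|,|\phi_{x,2}|)$, the last integral is at most

$$
4\int|\phi_{x,1}|f+\frac4{N\eta}\int|\phi_{x,2}|^2f\le8M[K_1]+\frac{4M}{N\eta}\big[|K_2|^2\big].
$$

Insert this into (13), and optimize over $\eta$ and over the decomposition. We obtain $\mathbb E_F\|Y\|_w\le au+C\omega_N(K)$. The lemma follows from (12), since $a\le2M^2$ and, by (7), $a/N\le2M\omega_N(K)$. ∎

### 3.4 One velocity derivative of $P$

Put $\Lambda(t)=\int\log(1+|z|)\,P^{(1)}_t(z)\,\mathrm dz$.

**Lemma 7.** *For $t\le T$,*

$$
\int_0^t\|\nabla_{v_2}P_\tau\|_1\,\mathrm d\tau\le C\sigma^{-1/2}(1+\Lambda(t))^{1/2}.
$$

*Proof.* Let $n=N-1$. The drift of the $n$-particle system has constant divergence $-n\gamma d$, because the interaction force does not depend on the velocities.

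Suppose first that $f_0\in C_c^\infty$ and $f_0\le2M$. If $\Psi_t$ is the stochastic flow, then

$$
P_t=e^{tn\gamma d}\,\mathbb E[P_0\circ\Psi_t^{-1}].
$$

So $P_t$ is a Schwartz function, uniformly for $t\le T$.

Let $h_\eta(p)=(p+\eta)\log(p+\eta)-\eta\log\eta$. It satisfies $h_\eta''(p)=1/(p+\eta)$ and $ph_\eta'(p)-h_\eta(p)\le p$. Integration by parts gives

$$
\frac{\mathrm d}{\mathrm dt}\int h_\eta(P)+\sigma\sum_{j\ge2}\int\frac{|\nabla_{v_j}P|^2}{P+\eta}\le n\gamma d.
$$

Integrate in time, let $\eta\to0$, and use symmetry:

$$
\int P_t\log P_t+4n\sigma\int_0^t\|\nabla_{v_2}\sqrt{P_\tau}\|_2^2\,\mathrm d\tau\le n\log(2M)+tn\gamma d.
$$

Let $q(z)=c_d(1+|z|)^{-2d-1}$, normalized to be a probability density. Nonnegativity of relative entropy gives

$$
\int P_t\log P_t\ge\int P_t\log q^{\otimes n}=n\big(\log c_d-(2d+1)\Lambda(t)\big).
$$

Dividing by $n$, we find

$$
\sigma\int_0^t\|\nabla_{v_2}\sqrt{P_\tau}\|_2^2\,\mathrm d\tau\le C(1+\Lambda(t)). \tag{14}
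$$

For general $f_0$, choose probability densities in $C_c^\infty$, bounded by $2M$, that converge to $f_0$ in $L^1$ with weight $1+\log(1+|z|)$. Keep $N$ and $K$ fixed. The evolution is linear and its drift grows at most linearly. So the corresponding laws converge in $L^1$ with logarithmic weight, uniformly on $[0,T]$.

In particular $\Lambda(t)$ converges, and the square roots of the densities converge in $L^2$. Thus (14) passes to the limit by weak lower semicontinuity.

Finally, $\|\nabla_{v_2}P\|_1\le2\|\nabla_{v_2}\sqrt P\|_2$. Apply the Cauchy–Schwarz inequality in time. ∎

The next lemma is the only place where the sign or the supremum of $K$ enters the estimates.

**Lemma 8.** *We have $\Lambda(t)\le C+2\ell\,u(t)$. Under (5), $\Lambda(t)\le C$.*

*Proof.* In this proof $Z_2,\dots,Z_N$ denote the particles of the system with law $P$.

Put $\xi=|Z_2(0)|+\sup_{t\le T}|B_2(t)|$, so that $\mathbb E\log(1+\xi)\le C$. The equations of motion give $|Z_2(t)|\le C(\|K\|_\infty+\xi)$. Hence

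$$
\mathbb E\big(\log(1+|Z_2(t)|)-\ell\big)_+\le C.
$$

By (9),

$$
\mathbb E\min\big(\log(1+|Z_2(t)|),\ell\big)\le\int\log(1+|z|)f_t+2\ell u(t)\le C+2\ell u(t).
$$

Adding these two bounds proves the first claim.

Under (5), consider the energy

$$
\mathcal H=\frac12\sum_{j\ge2}|V_j|^2+\frac1{2N}\sum_{\substack{i,j\ge2\\ i\ne j}}W(X_i-X_j).
$$

Initially $\mathbb E\mathcal H\le n(M+\|W\|_1\|\rho_0\|_\infty)\le Cn$, where $n=N-1$. Since $W$ is even, the terms containing $\nabla W$ cancel in Itô's formula. Since $W\ge0$,

$$
\frac{\mathrm d}{\mathrm dt}\mathbb E\mathcal H\le\sum_{j\ge2}\big(\|K_0\|_\infty\mathbb E|V_j|+\sigma d\big)\le\mathbb E\mathcal H+Cn. \tag{15}
$$

By Grönwall's lemma and symmetry, $\mathbb E|V_2(t)|^2\le C$. The second claim now follows from

$$
\log(1+|Z_2(t)|)\le\log(1+|X_2(0)|)+|V_2(t)|+\int_0^t|V_2(\tau)|\,\mathrm d\tau.\qquad∎
$$

### 3.5 Closing the estimate

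Fix a decomposition $K=K_1+K_2$ with $[K_1]$ and $[|K_2|^2]$ finite. Write the right side of (10) as $S+\operatorname{div}_V(bG)$, where

$$
b_1=0,\qquad b_j=\frac1NK_2(x_j-x_1)\quad(j\ge2),
$$

$$
S=R(z_1)P+(E^N-E)(x_1)\cdot\nabla_vf(z_1)\,P+\frac{f(z_1)}N\sum_{j\ge2}K_1(x_j-x_1)\cdot\nabla_{v_j}P.
$$

In each term we integrate first in $z_1$. By (6) and the symmetry of $P$,

$$
\int|b|^2G\le\frac MN\big[|K_2|^2\big],
$$

$$
\|S_t\|_1\le\|R_t\|_1+\mathbb E_{P_t}\|E^N-E\|_{w_t}+M[K_1]\,\|\nabla_{v_2}P_t\|_1.
$$

Lemmas 5, 6 and 7 now yield

$$
u(t)\le\|R\|_{L^1_{t,z}}+C\int_0^tu+C\omega_N(K)+\frac C{\sqrt\sigma}\Big([K_1](1+\Lambda(t))^{1/2}+N^{-1/2}\big[|K_2|^2\big]^{1/2}\Big).
$$

Take the infimum over decompositions. Since $\sigma\le M$, we have $\omega_N(K)\le C\delta$, and so

$$
u(t)\le\|R\|_{L^1_{t,z}}+C\int_0^tu(\tau)\,\mathrm d\tau+C\delta\,(1+\Lambda(t))^{1/2}. \tag{16}
$$

Under (5), Lemma 8 bounds the last term by $C\delta$. In general it bounds that term by

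$$
C\delta+C\delta\sqrt{\ell u(t)}\le C\delta+C\delta^2\ell+\tfrac12u(t).
$$

Absorb $\frac12u(t)$ into the left side of (16). The function $u$ is measurable and bounded by $2$, so Grönwall's lemma applies. Together with (9), this proves Theorem 4. ∎

## 4. Proofs of Theorems 1–3

### 4.1 Removing the cutoff

**Proposition 9.** *Let $K=-\nabla W+K_0$ be repulsive, with $[K],\|W\|_1,\|K_0\|_\infty\le M$. Let $0\le\gamma\le M$ and $0<\sigma\le M$. Let $f$ be $M$-regular with $R=\mathcal R_{K,\gamma,\sigma}[f]\in L^1_{t,z}$. Then (1) has a unique global strong solution, and*

$$
\sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le C(d,T,M)\,k\Big(\frac{\omega_N(K)}{\sqrt\sigma}+\|R\|_{L^1_{t,z}}\Big).
$$

*Proof.* **Well-posedness.** The initial positions are almost surely distinct, and the drift is locally Lipschitz away from collisions. So there is a unique maximal strong solution.

Let $\tau_m$ be the first time at which the energy $\mathcal H$ of all $N$ particles is at least $m$. While $\mathcal H\le m$, the velocities are bounded and the mutual distances are bounded below. Hence the solution exists up to $\tau_m$.

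The computation (15), stopped at $\tau_m$, bounds $\mathbb E\mathcal H(t\wedge\tau_m)$ uniformly in $m$. Thus $\mathbb P(\tau_m\le t)\le C_{N,t}/m$. The solution is therefore global and has no collisions.

**Smooth approximation.** The force $K^\varepsilon=K*\chi_\varepsilon$ belongs to $C_b^\infty$. It satisfies (5), with $W*\chi_\varepsilon$ and $K_0*\chi_\varepsilon$. With $E=K*\rho$,

$$
\|\mathcal R_{K^\varepsilon,\gamma,\sigma}[f]-R\|_{L^1_{t,z}}\le r(\varepsilon):=\int_0^T\!\!\int|E*\chi_\varepsilon-E|\,w\,\mathrm dx\,\mathrm dt. \tag{17}
$$

The field $E$ is bounded by (6), so $r(\varepsilon)\to0$ by dominated convergence. By Theorem 4 and (8), the marginals $F^\varepsilon_{N,k}$ of the system with force $K^\varepsilon$ satisfy

$$
\|F^\varepsilon_{N,k}(t)-f_t^{\otimes k}\|_1\le Ck\Big(\frac{\omega_N(K)}{\sqrt\sigma}+\|R\|_{L^1_{t,z}}+r(\varepsilon)\Big).
$$

**The limit $\varepsilon\to0$ at fixed $N$.** Use the same initial data and Brownian motions for all the systems. After subtracting $\sqrt{2\sigma}B_i$ from $V_i$, they become ordinary differential equations.

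Almost surely, the exact trajectory on $[0,T]$ stays in a compact set of collision-free configurations. Near that set the exact drift is Lipschitz, and the mollified drifts converge to it uniformly. Hence the trajectories converge almost surely, and $F^\varepsilon_{N,k}(t)\to F_{N,k}(t)$ weakly.

Total variation is lower semicontinuous under weak convergence. This gives the stated bound. ∎

### 4.2 The three theorems

*Proof of Theorem 2.* Apply Proposition 9 with $R=0$. ∎

*Proof of Theorem 1.* By Proposition 10 below, the Vlasov–Poisson solution is regular on $[0,T]$. Moreover, $\operatorname{div}_v(vf)$ and $\Delta_vf$ belong to $L^1_{t,z}$. Since

$$
\mathcal R_{K,\gamma,\sigma}[f]=-\gamma\operatorname{div}_v(vf)-\sigma\Delta_vf,
$$

we have $\|R\|_{L^1_{t,z}}\le C(\gamma+\sigma)$. By (3) with $d=3$ and $s=1$, $\omega_N(K)\le CN^{-1/3}$. Apply Proposition 9. ∎

*Proof of Theorem 3.* (a) Apply Theorem 4 to $K*\chi_\varepsilon$. Use (8), (17) and the bound $\|K*\chi_\varepsilon\|_\infty\le C\varepsilon^{-d}$.

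(b) Put $K=-x/|x|^3$ and $K^\varepsilon=-x/(|x|^2+\varepsilon^2)^{3/2}$. Then $|K^\varepsilon|\le\min(|x|^{-2},\varepsilon^{-2})$. It follows that

$$
[K^\varepsilon]\le C,\qquad\omega_N(K^\varepsilon)\le CN^{-1/3},\qquad\log(2+\|K^\varepsilon\|_\infty)\le C\log(2/\varepsilon).
$$

For $\varepsilon=1$, the difference $K^\varepsilon-K$ is $O(|x|^{-2})$ at the origin and $O(|x|^{-4})$ at infinity. By scaling, $\|K^\varepsilon-K\|_1=C\varepsilon$.

The solution $f$ is regular by Proposition 10. Replacing $K$ by $K^\varepsilon$ thus changes the residual by at most $TM^2\|K^\varepsilon-K\|_1\le C\varepsilon$ in $L^1_{t,z}$. For the Vlasov–Poisson solution there is the further residual $C(\gamma+\sigma)$, as above. Apply Theorem 4. ∎

## 5. Existence of regular solutions

This section is standard. We include it to verify the hypotheses on $f$. Fix $m>2d+2$ and set

$$
\|g\|_{(j)}=\max_{i\le j}\|(1+|z|)^m\nabla_z^ig\|_\infty.
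$$

A solution with $\sup_{t\le T}\|f_t\|_{(2)}<\infty$ is regular, and $\operatorname{div}_v(vf),\Delta_vf\in L^1_{t,z}$.

We use two classical theorems for $d=3$ and $K=\pm x/|x|^3$.

- **Bouchut [2].** Let $\sigma>0$ and $\gamma\ge0$. Suppose $0\le f_0\in L^1\cap L^\infty$ has a finite velocity moment of some order greater than $6$. Then (2) has a unique global solution whose field $K*\rho$ is bounded on bounded time intervals.
- **Pfaffelmoser [24], Schaeffer [13]; see also [11, 22].** Let $\gamma=\sigma=0$ and $0\le f_0\in C_c^1$. Then (2) has a unique global classical solution. Its support and its field are bounded on bounded time intervals.

**Proposition 10.** *Let $K\in L^1+L^\infty$ and $\gamma,\sigma\ge0$. Let $f_0$ be a probability density with $\|f_0\|_{(2)}<\infty$. Then (2) has a solution with $\sup_{t\le T}\|f_t\|_{(2)}<\infty$ for some $T>0$. Under the hypotheses of either theorem above, this holds for every $T$.*

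*Proof.* For a prescribed field $E\in L^\infty_tW^{2,\infty}_x$, the linear equation is solved by

$$
f_t=e^{t\gamma d}\,\mathbb E[f_0\circ\Psi_t^{-1}],
$$

where $\Psi_t$ is the one-particle stochastic flow. Put $e_j(t)=\int_0^t\|\nabla^jE\|_\infty$. Grönwall's lemma for the flow and its first two derivatives gives, on bounded time intervals,

$$
\begin{aligned}
\|f_t\|_{(0)}&\le C(1+e_0)^m,\\
\|f_t\|_{(1)}&\le C(1+e_0)^me^{Ce_1},\\
\|f_t\|_{(2)}&\le C(1+e_0)^me^{Ce_1}(1+e_2).
\end{aligned} \tag{18}
$$

Conversely, (6) gives $\|\nabla^j(K*\rho_g)\|_\infty\le C[K]\,\|g\|_{(j)}$, where $\rho_g=\int g\,\mathrm dv$.

Consider the map sending $g$ to the linear solution with field $K*\rho_g$. For $A$ large and $T$ small, it preserves the set of families of probability densities with $\sup_t\|g_t\|_{(2)}\le A$. This set is closed in $C([0,T];L^1)$. By Duhamel's formula and (6), two images satisfy

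$$
\|f_t-\tilde f_t\|_1\le\int_0^t\!\!\int|K*(\rho_g-\rho_{\tilde g})|\,|\nabla_vf|\le CA[K]\int_0^t\|g_\tau-\tilde g_\tau\|_1\,\mathrm d\tau.
$$

So the map is a contraction for small $T$. Its fixed point solves (2), and can be continued as long as $\|f_t\|_{(2)}$ stays bounded.

In the two Coulomb cases, uniqueness identifies this solution with the global one. Thus $e_0$ is bounded on bounded intervals, and so is $\|f_t\|_{(0)}$. The classical logarithmic estimate for the Coulomb field [11, 12] then gives

$$
\|\nabla E\|_\infty\le C(1+\|\rho\|_1+\|\rho\|_\infty)\log(2+\|\nabla\rho\|_\infty)\le C\log(2+\|f_t\|_{(1)}).
$$

The second bound in (18) and Grönwall's lemma control $\log(2+\|f_t\|_{(1)})$. The third bound then reads $\|f_t\|_{(2)}\le C+C\int_0^t\|f_\tau\|_{(2)}\,\mathrm d\tau$. Hence $\|f_t\|_{(2)}$ stays bounded on every bounded interval. ∎
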